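\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathsf G}
\newcommand{\cC}{\mathcal C}
\newcommand{\Ms}{\mathsf M}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Alt}{\mathsf{Alt}}

\begin{document}
\title{Representation Graphs and the Kazhdan--Wenzl Theorem\\ in All Lie Types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\GG$ be a connected reductive complex group with no direct factor $\mathsf{SO}_{2n+1}$, for example any simply connected semisimple group. We prove that every semisimple pivotal category with the fusion rules of $\GG$ is the representation category of a Drinfeld--Jimbo deformation of $\GG$, twisted by a $3$-cocycle on the character group of the center. The same conclusion holds for braided categories and for rigid $C^*$-tensor categories. The proof is uniform in the root system. It builds the quantum group on the edge spaces of the representation graphs, starting from the growth rate of the number of walks.
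\end{abstract}

\noindent\textbf{MSC Numbers (2020)}: 18M05, 17B37, 20G42, 05E10\\
\textbf{Keywords}: representation graph, fusion rules, quantum group, centralizer algebra, Poincar\'e series

\section{Introduction}

Let $\GG$ be a connected reductive group over $\CC$, with irreducible modules $\GG^\lam$ indexed by the dominant weights. Each finite-dimensional module $V$ has a \emph{representation graph} $\mathcal R_V(\GG)$, whose edges from $\lam$ to $\mu$ count the copies of $\GG^\mu$ in $\GG^\lam\ot V$. The graph determines:
\begin{itemize}
\item the multiplicity $\mathsf m_k^\lam$ of $\GG^\lam$ in $V^{\ot k}$, as a number of walks starting at $0$;
\item the Poincar\'e series $\sum_k\mathsf m_k^\lam t^k$, among them the series of the tensor invariants;
\item the Bratteli diagram of the centralizer algebras $\mathsf Z_k=\End_\GG(V^{\ot k})$.
\end{itemize}
Benkart \cite{B} develops this dictionary for finite groups and computes the series for the finite subgroups of $\mathsf{SU}_2$. For those groups the dictionary can be read backwards: by the McKay correspondence \cite{Mc}, the graph determines the subgroup.

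We ask how far it can be read backwards for $\GG$. A graph does not display the relative position of $\mathsf Z_k\ot1$ and $1\ot\mathsf Z_k$ inside $\mathsf Z_{k+1}$. That information lies in the associativity of the tensor product, and it can vary while the graphs stay fixed. Define a \emph{category of type} $\GG$ to be a semisimple $\CC$-linear monoidal category whose simple objects $V_\lam$ are indexed by the dominant weights, with $V_0$ the unit and $\End(V_\lam)=\CC$, and in which $V_\lam\ot V_\mu$ decomposes as $\GG^\lam\ot\GG^\mu$ does. Equivalently, it has the same representation graphs as $\GG$. There are two standard sources of such categories.
\begin{itemize}
\item The modules for a quantum group $\GG_q$ form a category $\Rep(\GG_q)$ of type $\GG$ when $q$ is $1$ or not a root of unity.
\item A category $\cC$ of type $\GG$ is graded by $X/Q$, the weight lattice modulo the root lattice. Multiplying its associator by a $3$-cocycle $\omega$ on $X/Q$ gives the \emph{twist} $\cC^\omega$.
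\end{itemize}
For $\mathsf{SL}_n$ these account for all the rigid examples (see \cite{FK} for $n=2$).

\begin{prop}{\rm(Kazhdan and Wenzl \cite{KW})}\label{P:KW}
A rigid category of type $\mathsf{SL}_n$ is monoidally equivalent to a twist of $\Rep((\mathsf{SL}_n)_q)$ for some $q$.
\end{prop}

It has been a long-standing problem to extend this result to other groups. Its unitary form is the categorical part of the problem, going back to Woronowicz \cite{Wo}, of finding the compact quantum groups that have the representation theory of a given compact Lie group (see \cite{NY2}). Tuba and Wenzl \cite{TW} classified the braided categories of orthogonal and symplectic type. Copeland \cite{Co} treated ribbon categories of type $\mathsf{SO}_N$, and Copeland and Edie-Michell \cite{CEM} pivotal categories of type $\mathsf{SO}_4$. For $\mathsf G_2$, see \cite{MPS,MW}. We understand that Grossman, Neshveyev and Yamashita have shown a braiding to exist automatically in several of these cases. These works use a small generating object whose centralizer algebras have a manageable description. To our knowledge the problem was open for $\mathsf F_4,\mathsf E_6,\mathsf E_7,\mathsf E_8$, even for braided or unitary categories.

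Our aim is to solve the problem for pivotal categories, and for braided ones, in all Lie types. Theorem \ref{T:main} attaches a number $\tau_\al$ to each simple root and shows that a category of type $\GG$ is a twist of some $\Rep(\GG_q)$ exactly when none of these numbers vanishes, and exactly when it is pivotal. We do not decide whether rigidity alone suffices outside the case of Proposition \ref{P:KW}, and we do not treat the truncated fusion rules that occur at roots of unity.

Our weight spaces and our raising and lowering operators are modeled on a construction of Kazhdan and Lusztig \cite{KL}, as presented by Neshveyev and Tuset \cite{NT}. In that construction the associator is known in advance and the braiding supplies the tensor structure. Neither is available here. Instead, a count of walks gives the dimensions of the weight spaces, a path along the edges of the weight polytope shows that $\tau_\al\ne0$, and the presentation of tensor products due to Parthasarathy, Ranga Rao and Varadarajan \cite{PRV} replaces the braiding.

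\section{Categories of type $\GG$ and their representation graphs}

\subsection{The classification theorem}

Let $X$ be the character lattice of a maximal torus of $\GG$, and $X^+$ the monoid of dominant weights. For a simple root $\al$, call $\lam_\al=\langle\lam,\al^\vee\rangle$ the \emph{$\al$-level} of $\lam$. The \emph{height} of $\lam$ is $h(\lam)=\sum_{\beta>0}\langle\lam,\beta^\vee\rangle$. A statement holds for \emph{deep} $\lam$ if it holds once all the levels of $\lam$ are large enough.

We assume throughout that $\GG$ has no direct factor $\mathsf{SO}_{2n+1}$, $n\geq1$. Equivalently, for each simple root $\al$ there is a weight of $\al$-level $1$, and this is the form in which the assumption is used. There is always a weight of $\al$-level $0$ whose other levels are positive. Adding multiples of it shows that the dominant weights of $\al$-level $0$ generate $X_\al=\{\lam\mid\lam_\al=0\}$, and that those of $\al$-level $1$ generate $X$.

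We need two classical facts about the fusion rules. For an object $V$ of a category of type $\GG$, write $\dim V$ and $\mathsf d_\mu(V)$ for the dimension and the weight multiplicities of the corresponding $\GG$-module.
\begin{itemize}
\item[(F1)] A product of simple objects whose highest weights have sum $\eta$ contains only summands $V_\kappa$ with $\kappa\le\eta$. For $\al$ simple, the multiplicity of $V_{\eta-j\al}$ is given by the Clebsch--Gordan rule for $\mathfrak{sl}_2$, applied to the $\al$-levels.
\item[(F2)] The multiplicity of $V_{\lam+\mu}$ in $V_\lam\ot V$ is at most $\mathsf d_\mu(V)$, with equality for deep $\lam$.
\end{itemize}

A \emph{parameter} $q$ assigns to each component of the Dynkin diagram a number in $\CC^\times$ that is $1$ or not a root of unity. Put $q_\al=q^{(\al,\al)/2}$, where short roots have $(\al,\al)=2$. Write $[n]_\al=q_\al^{n-1}+q_\al^{n-3}+\dots+q_\al^{1-n}$ and $[-n]_\al=-[n]_\al$ for $n\ge0$. An object of $\Rep(\GG_q)$ is a finite-dimensional $X$-graded space with operators $e_\al,f_\al$ of degrees $\al,-\al$ ($\al$ simple) such that
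\begin{equation}\label{eq:uq}
[e_\al,f_\beta]=\delta_{\al,\beta}\,[\mu_\al]_\al\qquad\text{on the weight space of weight }\mu.
\end{equation}
The quantum Serre relations then hold automatically, by rank one theory applied to the adjoint action on the linear endomorphisms of the space. On a tensor product, $e_\al$ and $f_\al$ act by
\begin{equation}\label{eq:cop}
e_\al\ot1+K_\al\ot e_\al\qquad\text{and}\qquad 1\ot f_\al+f_\al\ot K_\al^{-1},
\end{equation}
where $K_\al=q_\al^{\mu_\al}$ in weight $\mu$. We use the following standard results (see \cite{APW}, \cite[Ch.~5]{J}, and for (Q2) also \cite{PRV}, \cite[Sec.~23.3]{L}).
\begin{itemize}
\item[(Q1)] $\Rep(\GG_q)$ is semisimple and pivotal, and its simple objects have the Weyl characters.
\item[(Q2)] Let $A,B$ be simple objects, with a lowest weight vector $v^-\in A$ of weight $-\lam$ and a highest weight vector $w^+\in B$ of weight $\mu$. Evaluation at $v^-\ot w^+$ identifies $\Hom(A\ot B,N)$ with the space of vectors of weight $\mu-\lam$ in $N$ that are killed by all $e_\al^{\lam_\al+1}$.
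\end{itemize}

Let $\cC$ be a category of type $\GG$. We write $P$ for the projection of any product $V_\lam\ot V_\mu$ onto its summand $V_{\lam+\mu}$. Given a simple root $\al$, choose $\kappa\in X^+$ with $\kappa_\al=1$ and set
\[
\tau_\al=\text{trace of }(P\ot1)(1\ot P)\text{ on }\Hom(V_{3\kappa-\al},V_\kappa^{\ot3}).
\]
This space has dimension $2$, and Lemma \ref{L:tau} will show that $\tau_\al$ is independent of $\kappa$.

\begin{thm}\label{T:main}
Let $\GG$ be a connected reductive complex group with no direct factor $\mathsf{SO}_{2n+1}$. The following are equivalent for a category $\cC$ of type $\GG$:
\begin{itemize}
\item[\rm(a)] $\cC$ is rigid and admits a pivotal structure;
\item[\rm(b)] $\tau_\al\neq0$ for every simple root $\al$;
\item[\rm(c)] $\cC$ is monoidally equivalent to $\Rep(\GG_q)^\omega$ for a parameter $q$ and a $3$-cocycle $\omega$ on $X/Q$.
\end{itemize}
These conditions hold whenever $\cC$ admits a braiding. When they hold, $\tau_\al=(q_\al+q_\al^{-1})^{-2}$.
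\end{thm}

Twists of pivotal categories are pivotal, so (c) implies (a). We derive (b) from (a), and from a braiding, in Section \ref{S:nonzero}. The implication from (b) to (c) is completed in Section \ref{S:tensor}.

\begin{remark}
Some hypothesis on $\cC$ is needed: the linearized category of crystals (see \cite{HK}) is of type $\GG$ and has every $\tau_\al=0$. The restriction on $\GG$ is needed as well. The representations of the supergroup $\mathsf{OSp}(1|2n)$ give a pivotal category of type $\mathsf{SO}_{2n+1}$ that is not on the list. The spin groups are covered by the theorem.
\end{remark}

\subsection{Edge spaces}

We may take $\cC$ to be strict. For $\lam,\mu\in X^+$ fix morphisms
\[
\iota_{\lam,\mu}:V_{\lam+\mu}\to V_\lam\ot V_\mu,\qquad \pi_{\lam,\mu}:V_\lam\ot V_\mu\to V_{\lam+\mu},\qquad \pi\iota=1,
\]
equal to the identity if $\lam$ or $\mu$ is $0$. Subscripts are omitted when the context determines them. By (F1) there are nonzero scalars $\Omega=\Omega(\nu,\lam,\mu)$ such that, for $V_\nu\ot V_\lam\ot V_\mu$,
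\begin{equation}\label{eq:Om}
(\iota\ot1)\iota=\Omega\,(1\ot\iota)\iota,\qquad \pi(\pi\ot1)=\Omega^{-1}\pi(1\ot\pi).
\end{equation}
Comparing the five bracketings of a fourfold product shows that $\Omega$ is a $3$-cocycle on $X^+$.

The \emph{edge space}
\[
\Ms^\lam_\mu(V)=\Hom(V_{\lam+\mu},V_\lam\ot V)
\]
has as its dimension the number of edges from $\lam$ to $\lam+\mu$. It is zero by convention if $\lam$ or $\lam+\mu$ is not dominant. Edges are concatenated by the associative product $f*g=(f\ot1)g$, and by semisimplicity this product gives an isomorphism
\begin{equation}\label{eq:path}
\bigoplus_\mu \Ms^\lam_\mu(V)\ot\Ms^{\lam+\mu}_{\eta-\mu}(W)\;\cong\;\Ms^\lam_\eta(V\ot W).
\end{equation}
We say that the summand indexed by $\mu$ has height $h(\mu)$.

Morphisms $p:Y\ot V_\lam\to V_{\lam'}$ and $u:V_{\lam'+\mu'}\to Y\ot V_{\lam+\mu}$ define a map, natural in $V$,
\[
L(p,u):\Ms^\lam_\mu(V)\to\Ms^{\lam'}_{\mu'}(V),\qquad f\mapsto(p\ot1_V)(1_Y\ot f)u.
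\]
It is immediate that, for any morphism $\varphi:Y\to Y'$,
\begin{equation}\label{eq:L}
\begin{split}
L(p',u')L(p,u)&=L\big(p'(1\ot p),(1\ot u)u'\big),\\
L\big(p(\varphi\ot1),u\big)&=L\big(p,(\varphi\ot1)u\big).
\end{split}
\end{equation}
If $Y=V_\nu$, then also
\begin{equation}\label{eq:tri}
L(p,u)(f*g)=L(p,\iota)f*L(\pi,u)g+\text{terms of smaller height}.
\end{equation}
To see this, insert between $1\ot f\ot1$ and $1\ot g$ a decomposition of $V_\nu\ot V_{\lam+\mu}$ into simple summands. A summand $V_\kappa$ contributes a term of height $h(\kappa-\lam')$. The summand $V_{\nu+\lam+\mu}$ gives the displayed term, and all others have smaller highest weight.

\subsection{Walks and translation of edges}

For $\nu\in X^+$ define the \emph{translation} $T_\nu=L(\pi,\iota):\Ms^\lam_\mu(V)\to\Ms^{\nu+\lam}_\mu(V)$. By \eqref{eq:Om} and \eqref{eq:L},
\begin{equation}\label{eq:TT}
T_{\nu'}T_\nu=\frac{\Omega(\nu',\nu,\lam)}{\Omega(\nu',\nu,\lam+\mu)}\,T_{\nu'+\nu}.
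\end{equation}

\begin{prop}\label{P:stable}
Fix $V$ and $\mu$. For deep $\lam$, every translation $T_\nu:\Ms^\lam_\mu(V)\to\Ms^{\nu+\lam}_\mu(V)$ is bijective.
\end{prop}

\begin{proof}
Order $X^+$ by $\lam\preceq\lam+\nu$ for $\nu\in X^+$. By \eqref{eq:TT}, the rank of $T_\nu$ on $\Ms^\lam_\mu(V)$ is nonincreasing in $\nu$, and its eventual value is nondecreasing in $\lam$. Let $r_\mu(V)\le\mathsf d_\mu(V)$ be the limit of these eventual values. If $\delta$ is strictly dominant, then for any $\lam$ the number $r_\mu(V)$ is the dimension of the direct limit of the spaces $\Ms_\mu^{\lam+n\delta}(V)$ under $T_\delta$.

By \eqref{eq:tri}, translation preserves the filtration of \eqref{eq:path} by height and acts on the associated graded space as $T_\delta\ot T_\delta$. Direct limits are exact, so $r(V)=\sum_\mu r_\mu(V)$ satisfies $r(V\ot W)=r(V)r(W)$. It is also additive. Moreover $r(V_\kappa)\ge1$, since $T_\nu\iota_{\lam,\kappa}$ is a nonzero multiple of $\iota_{\nu+\lam,\kappa}$. Hence
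\[
r(V)^k=r(V^{\ot k})\ \ge\ \sum_\kappa\mathsf m_k^\kappa ,
\]
the number of walks of $k$ steps from $0$ on $\mathcal R_V(\GG)$. By Weyl's dimension formula, the simple summands of $V^{\ot k}$ have dimensions bounded by a polynomial in $k$. So the Poincar\'e series of these walks has radius of convergence $1/\dim V$ (compare \cite{COT}), and $r(V)\ge\dim V$. Therefore $r_\mu(V)=\mathsf d_\mu(V)$ for all $\mu$, and (F2) finishes the proof.
\end{proof}

Reversing all arrows gives spaces $\overline\Ms^\lam_\mu(V)=\Hom(V_\lam\ot V,V_{\lam+\mu})$ and translations $\overline T_\nu\bar f=\pi(1\ot\bar f)(\iota\ot1)$ with the same properties. The scalar in \eqref{eq:T­T} is inverted for $\overline T$. When $\Ms^\lam_\mu(V)$ is one-dimensional, define a number $c_\nu(\lam;V,\mu)$ by
\[
(\overline T_\nu\bar f)(T_\nu f)=c_\nu(\lam;V,\mu)\,\bar ff\qquad\big(f\in\Ms^\lam_\mu(V),\ \bar f\in\overline\Ms^\lam_\mu(V)\big),
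\]
where endomorphisms of simple objects are identified with scalars. Whenever both factors are defined,
\begin{equation}\label{eq:cc}
c_{\nu'+\nu}(\lam;V,\mu)=c_{\nu'}(\nu+\lam;V,\mu)\,c_\nu(\lam;V,\mu).
\end{equation}
If $\mathsf d_\mu(V)=1$, then $c_\nu(\lam;V,\mu)\ne0$ for deep $\lam$, by Proposition \ref{P:stable}.

\section{The parameter of a simple root}

In this section $\al$ is a fixed simple root, and ``level'' means $\al$-level. Let $V_\lam\ot_\al V_\mu$ be the part of $V_\lam\ot V_\mu$ whose highest weights lie in $\lam+\mu-\ZZ_{\ge0}\al$. By (F1), a discarded summand contributes only discarded summands to any further product. So $\ot_\al$ is a second monoidal structure on $\cC$, and we denote the resulting category by $\cC_\al$. If $y\in X^+$ has level $0$, then
\[
V_y\ot_\al V_\lam\cong V_{y+\lam}\cong V_\lam\ot_\al V_y.
\]
Thus tensoring with $V_y$ on either side is fully faithful in $\cC_\al$.

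\subsection{Chebyshev polynomials}

For dominant $\nu,\lam,\mu$ of positive level, the space
\[
N(\nu,\lam,\mu)=\Hom(V_{\nu+\lam+\mu-\al},V_\nu\ot V_\lam\ot V_\mu)
\]
is two-dimensional, and $P\ot1$ and $1\ot P$ act on it as idempotents $P',P''$ of rank one. Let $\tau(\nu,\lam,\mu)$ be the trace of $P'P''$. Then $(1-P')(1-P'')$ has the same trace $\tau$, while $P'(1-P'')$ and $(1-P')P''$ have trace $1-\tau$. The definition of $c_\nu$ gives
\begin{equation}\label{eq:ctau}
c_\nu(\lam;V_\mu,\mu-\al)=1-\tau(\nu,\lam,\mu).
\end{equation}
These numbers can be expressed through the quantum integers $[n]$, which are Chebyshev polynomials in $[2]$.

\begin{lem}\label{L:tau}
The number $\tau(\nu,\lam,\mu)=\tau(a,b,c)$ depends only on the levels $a,b,c$ of $\nu,\lam,\mu$. If $\tau_\al=\tau(1,1,1)$ is zero, then all $\tau(a,b,c)$ are zero. Otherwise write $\tau_\al=(q_\al+q_\al^{-1})^{-2}$. Then $[n]=[n]_\al$ is nonzero for all $n\ge1$, and
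\begin{equation}\label{eq:tau}
\tau(a,b,c)=\frac{[a][c]}{[a+b][b+c]},\qquad 1-\tau(a,b,c)=\frac{[b][a+b+c]}{[a+b][b+c]}.
\end{equation}
\end{lem}

\begin{proof}
We work in $\cC_\al$. Let $y\in X^+$ have level $0$. Adding $y$ to $\nu$ does not change $\tau$, by full faithfulness. A factor $V_y$ inserted between two of the three factors can be absorbed into either neighbor, and the two idempotents are the same in both readings. So adding $y$ to $\lam$ or to $\mu$ does not change $\tau$ either. Two dominant weights of the same level become equal after such additions, which proves the first assertion.

We now use a form of Wenzl's recursion \cite{We}. Let $\kappa\in X^+$ have level $1$. On a tensor power of $V_\kappa$, let $\epsilon_j$ be $1-P$ on the factors $j,j+1$, and let $p_n$ project the first $n$ factors onto $V_{n\kappa}$. On the third power, $\epsilon_1$ and $\epsilon_2$ kill $V_{3\kappa}$ and have rank one on $N(\kappa,\kappa,\kappa)$. Hence $\epsilon_{n+1}\epsilon_n\epsilon_{n+1}=\tau_\al\epsilon_{n+1}$. Since $V_{n\kappa}\ot_\al V_\kappa$ has just two summands and $\epsilon_np_{n+1}=0$,
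\[
p_n\epsilon_np_n=x_n(p_n-p_{n+1})
\]
for a scalar $x_n$. Here $x_1=1$, and taking traces shows that $x_{n+1}=1-\tau(n,1,1)$. Multiply the displayed equation on both sides by $\epsilon_{n+1}$, which commutes with $p_n$, and take the trace on $N(n\kappa,\kappa,\kappa)$. The result is
\begin{equation}\label{eq:rec}
\tau_\al=x_n(1-x_{n+1}).
\end{equation}
If $\tau_\al=0$, then every $x_n$ is $1$. If $\tau_\al\ne0$, then no $x_n$ vanishes, and induction gives $[n]\neq0$ and $x_n=[n+1]/([2][n])$.

In both cases, \eqref{eq:cc} and \eqref{eq:ctau} give $1-\tau(a,b,1)=x_{a+b}/x_b$. The same two identities for the reversed tensor product give
\[
1-\tau(a,b,c+1)=\big(1-\tau(a,b,c)\big)\big(1-\tau(a,b+c,1)\big).
\]
Thus $1-\tau(a,b,c)=\prod_{j=b}^{b+c-1}x_{a+j}/x_j$, and the lemma follows.
\end{proof}

\subsection{Pivotal and braided categories}\label{S:nonzero}

Duals in $\cC$ do not evidently give duals in $\cC_\al$, so the nonvanishing of $\tau_\al$ is not a rank one matter. We show that if $\tau_\al=0$, then the dimension function satisfies a difference equation that contradicts Weyl's character formula.

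\begin{prop}\label{P:piv}
If $\cC$ is pivotal, then $\tau_\al\ne0$.
\end{prop}

\begin{proof}
Suppose that $\tau_\al=0$, and fix $\kappa\in X^+$ of level $1$. Let $\mathcal F$ be the multiplicative group of $\CC^\times$-valued functions defined for deep $\lam$, two functions being identified if they agree for deep $\lam$. The group ring $\ZZ[X]$ acts on $\mathcal F$, with $(\mathrm e^xg)(\lam)=g(\lam+x)$.

\emph{Step 1: a cocycle for each chamber.} For $w$ in the Weyl group and $\mu\in X^+$, define $z_w(w\mu)\in\mathcal F$ by $\lam\mapsto c_\kappa(\lam;V_\mu,w\mu)$. The weight $w(\mu+\mu')$ occurs once in $\GG^\mu\ot\GG^{\mu'}$, and it belongs to the summand $\GG^{\mu+\mu'}$. In this weight \eqref{eq:tri} has no lower terms, and the same is true for $\overline T$. Consequently
\[
z_w(x+x')=z_w(x)\cdot\mathrm e^xz_w(x')\qquad(x,x'\in wX^+).
\]
This says that $x\mapsto(z_w(x),x)$ is a homomorphism from the monoid $wX^+$ to the group $\mathcal F\rtimes X$. So $z_w$ extends uniquely to a $1$-cocycle $X\to\mathcal F$. Clearly $z_1=1$.

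\emph{Step 2: crossing a wall.} Let $\gamma$ be a simple root and put $\beta=w\gamma$. The cocycles $z_w$ and $z_{ws_\gamma}$ agree on the common wall of $wX^+$ and $ws_\gamma X^+$. Hence their quotient $z=z_{ws_\gamma}/z_w$ satisfies $z(x')=1$ whenever $\langle x',\beta^\vee\rangle=0$. Any $1$-cocycle satisfies $(\mathrm e^{x'}-1)z(x)=(\mathrm e^x-1)z(x')$. So for such $x'$, the element $\mathrm e^{x'}-1$ annihilates every value of $z$.

In particular, $z_{s_\al}$ is trivial on $X_\al$. It is trivial at $s_\al\kappa=\kappa-\al$ too, by \eqref{eq:ctau} and Lemma \ref{L:tau}. Therefore $z_{s_\al}=1$.

For each positive root $\beta\ne\al$, choose $x_\beta\in X$ of positive level with $\langle x_\beta,\beta^\vee\rangle=0$. Take a reduced expression for the longest element $w_0$ that begins with $s_\al$. After its first step, it crosses the wall of each positive root $\beta\neq\al$ exactly once. Hence
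\[
\textstyle\prod_{\beta\ne\al}(\mathrm e^{x_\beta}-1)\quad\text{annihilates every value of }z_{w_0}.
\]

\emph{Step 3: the opposite chamber.} Let $D(\lam)$ be the dimension of $V_\lam$ for the right pivotal trace. It is nonzero \cite[Prop.~4.8.4]{EGNO}. The object $V_\kappa^*$ has lowest weight $-\kappa$, and $\Ms^\lam_{-\kappa}(V_\kappa^*)$ and $\overline\Ms^\lam_{-\kappa}(V_\kappa^*)$ are spanned by
\[
f_\lam=(\pi_{\lam-\kappa,\kappa}\ot1)(1\ot\mathsf{coev}),\qquad
\bar f_\lam=(1\ot\mathsf{ev}')(\iota_{\lam-\kappa,\kappa}\ot1),
\]
where $\mathsf{ev}':V_\kappa\ot V_\kappa^*\to V_0$ comes from the pivotal structure. The composite $\bar f_\lam f_\lam$ is the partial trace of $P$ on $V_{\lam-\kappa}\ot V_\kappa$, so it equals $D(\lam)/D(\lam-\kappa)$. By \eqref{eq:Om}, $T_\kappa f_\lam$ and $\overline T_\kappa\bar f_\lam$ are multiples of $f_{\kappa+\lam}$ and $\bar f_{\kappa+\lam}$ by mutually inverse scalars. Thus
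\[
z_{w_0}(-\kappa)(\lam)=\frac{D(\lam+\kappa)D(\lam-\kappa)}{D(\lam)^2}.
\]
Let $y_1,\dots,y_s$ be the list consisting of $\kappa$, $\kappa$ and the $x_\beta$, and put $y_I=\sum_{i\in I}y_i$. By Step 2, $\prod_i(\mathrm e^{y_i}-1)$ annihilates $D$. That is, for deep $\lam$,
\begin{equation}\label{eq:box}
\prod_{|I|\text{ even}}D(\lam+y_I)=\prod_{|I|\text{ odd}}D(\lam+y_I).
\end{equation}

\emph{Step 4: continuation to the wall.} Dimension is a ring homomorphism from the representation ring of $\GG$ to $\CC$. As $\ZZ[X]$ is integral over that ring, $D(\lam)=\mathsf{ch}_\lam(g)$ for some point $g$ of the maximal torus. Weyl's formula defines $\mathsf{ch}_\lam\in\ZZ[X]$ for all $\lam\in X$, and we extend $D$ accordingly. Then $D(\lam)=0$ whenever $\lam_\al=-1$.

Fix a strictly dominant $\delta$. For each $\lam\in X$, the sequence $(\mathsf{ch}_{\lam+n\delta})_{n\in\ZZ}$ satisfies the linear recurrence with characteristic polynomial $\prod_w(t-\mathrm e^{w\delta})$. So the difference of the two sides of \eqref{eq:box}, evaluated at $\lam+n\delta$, satisfies a linear recurrence with nonzero characteristic roots. It vanishes for large $n$, hence for all $n$. Thus \eqref{eq:box} holds on all of $X$.

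Take $\lam$ with $\lam_\al=-1$ and all other levels large. The left side of \eqref{eq:box} is zero. On the right every argument is dominant, because each $y_i$ has positive level, so the right side is nonzero. This is a contradiction.
\end{proof}

\begin{prop}\label{P:braid}
If $\cC$ is braided, then $\tau_\al\ne0$.
\end{prop}

\begin{proof}
The braiding restricts to $\cC_\al$. In the notation of Lemma \ref{L:tau}, it acts on $V_\kappa\ot_\al V_\kappa$ as a nonzero multiple of $1+t\epsilon_1$ with $t\neq-1$. The braid relation reads $t(1+t+\tau_\al t^2)(\epsilon_1-\epsilon_2)=0$. If $\tau_\al=0$, then $\epsilon_2\epsilon_1\epsilon_2=0$, so $\epsilon_1\neq\epsilon_2$ and $t=0$. But then the braiding of $V_\kappa\ot_\al V_\kappa$ with $V_\kappa$ is a scalar, and its naturality gives $\epsilon_1=\epsilon_2$, a contradiction.
\end{proof}

\subsection{The cocycle $\Omega$}

From now on assume that $\tau_\al\ne0$ for all simple roots $\al$.

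\begin{prop}\label{P:Om}
After twisting $\cC$ by a $3$-cocycle on $X/Q$ and rescaling the morphisms $\iota$ and $\pi$, we have $\Omega=1$.
\end{prop}

\begin{proof}
Since $\ZZ[X]$ is a localization of $\ZZ[X^+]$, restriction is an isomorphism $H^3(X,\CC^\times)\cong H^3(X^+,\CC^\times)$ \cite[X.4]{CE}. Antisymmetrization identifies this group with $\Hom(\bigwedge^3X,\CC^\times)$. Let $\Alt$ be the alternating form corresponding to $\Omega$. We claim that $\Alt(\al,\cdot,\cdot)=1$ for each simple root $\al$.

Work in $\cC_\al$, and let $y\in X^+$ have level $0$. The morphisms $\iota_{\mu,y}\pi_{y,\mu}$ are isomorphisms. For a word $A$ in the simple objects, they compose to an isomorphism $\gamma_A:V_y\ot A\to A\ot V_y$. For a morphism $\varphi:A\to A'$ between words, full faithfulness gives a unique $\Psi(\varphi):A\to A'$ with
\[
\gamma_{A'}(1\ot\varphi)=(\Psi(\varphi)\ot1)\gamma_A .
\]
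The map $\Psi$ is linear and respects composition and tensor products. Three applications of \eqref{eq:Om} give
\[
\Psi(\iota_{\mu,\nu})=\frac{\Omega(\mu,y,\nu)}{\Omega(y,\mu,\nu)\,\Omega(\mu,\nu,y)}\,\iota_{\mu,\nu},
\]
and $\pi_{\mu,\nu}$ is multiplied by the inverse scalar.

Let $\kappa\in X^+$ have level $1$, and put $\eta=2\kappa-\al$, a weight of level $0$. Let $i$ and $p$ be the inclusion and projection for the summand $V_\eta$ of $V_\kappa\ot V_\kappa$. The morphism
\[
Z=(1\ot p)(i\ot1):V_\eta\ot_\al V_\kappa\to V_\kappa\ot_\al V_\eta
\]
is nonzero because $\tau_\al\ne0$. It is fixed by $\Psi$, which multiplies $i$ and $p$ by inverse scalars. On the other hand $Z$ is a multiple of $\iota_{\kappa,\eta}\pi_{\eta,\kappa}$, which $\Psi$ multiplies by $\Alt(y,\kappa,\eta)^{-1}=\Alt(y,\kappa,\al)$. So this number is $1$. As $y$ and $\kappa$ vary, it follows that $\Alt(\al,\cdot,\cdot)$ is trivial on $X_\al\times X$. Since $X/X_\al$ is cyclic, the claim follows.

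Thus $\Alt$ descends to $X/Q$. Write $X/Q$ as a direct sum of cyclic groups with generators $g_i$. The trilinear map with values $\Alt(g_i,g_j,g_k)$ for $i<j<k$, and $1$ on the other triples of generators, is a $3$-cocycle whose antisymmetrization is $\Alt$. Twisting by it or by its inverse makes $\Omega$ a coboundary.
\end{proof}

Twisting does not change the numbers $\tau_\al$, so we assume henceforth that $\Omega=1$.

\section{Reconstruction of the quantum group}

By \eqref{eq:TT}, the translations now form a direct system. Define
\[
\Ms(V)=\bigoplus_{\mu\in X}\Ms_\mu(V),\qquad \Ms_\mu(V)=\varinjlim_\lam\Ms^\lam_\mu(V).
\]
By Proposition \ref{P:stable}, $\dim\Ms_\mu(V)=\mathsf d_\mu(V)$. For the moment, $q_\al$ denotes any solution of $\tau_\al=(q_\al+q_\al^{-1})^{-2}$. By Lemma \ref{L:tau}, it is $\pm1$ or not a root of unity.

\subsection{Raising and lowering operators}

\begin{lem}\label{L:norm}
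Fix a simple root $\al$. For all $\nu,\lam\in X^+$ of positive $\al$-level one can choose nonzero morphisms $a_{\nu,\lam}:V_{\nu+\lam-\al}\to V_\nu\ot V_\lam$ and $b_{\nu,\lam}:V_\nu\ot V_\lam\to V_{\nu+\lam-\al}$ such that, for all $x\in X^+$,
\begin{align*}
(\pi_{x,\nu}\ot1)(1\ot a_{\nu,\lam})\iota&=a_{x+\nu,\lam}=(\pi_{\nu,x}\ot1)(1\ot\iota_{x,\lam})a_{\nu,x+\lam},\\
\pi(1\ot b_{\nu,\lam})(\iota_{x,\nu}\ot1)&=b_{x+\nu,\lam}=b_{\nu,x+\lam}(1\ot\pi_{x,\lam})(\iota_{\nu,x}\ot1).
\end{align*}
\end{lem}

\begin{proof}
Let $\ell(\nu,\lam)$ be the line $\Hom(V_{\nu+\lam-\al},V_\nu\ot V_\lam)$. The outer expressions in the first row define linear maps
\[
T_x:\ell(\nu,\lam)\to\ell(x+\nu,\lam),\qquad R_x:\ell(\nu,x+\lam)\to\ell(\nu+x,\lam).
\]
From \eqref{eq:Om} with $\Omega=1$ we get $T_xT_y=T_{x+y}$, $R_xR_y=R_{x+y}$ and $T_xR_y=R_yT_x$.

Let $x$ have positive level. Then $T_x\neq0$ because $P'(1-P'')\ne0$ on $N(x,\nu,\lam)$, and $R_x\ne0$ because $P'P''\neq0$ on $N(\nu,x,\lam)$. Both statements follow from \eqref{eq:tau}. By the composition rules, $T_x$ and $R_x$ are then bijective for all $x\in X^+$.

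For fixed $\lam$, the $T$-compatible families $(a_{\nu,\lam})_\nu$ therefore form a line. The maps $R_x$ give a transitive system of isomorphisms between these lines, indexed by a directed set, so there is a compatible choice of generators. For $b$, reverse the arrows.
\end{proof}

For $\nu$ of positive $\al$-level and deep $\lam$, put
\begin{align*}
E^\nu&=L(b_{\nu,\lam},\iota_{\nu,\lam+\mu}):\Ms^\lam_\mu(V)\to\Ms^{\nu+\lam-\al}_{\mu+\al}(V),\\
F^\nu&=L(\pi_{\nu,\lam},a_{\nu,\lam+\mu}):\Ms^\lam_\mu(V)\to\Ms^{\nu+\lam}_{\mu-\al}(V).
\end{align*}
By \eqref{eq:L}, the identities of Lemma \ref{L:norm} give
\[
T_xE^\nu=E^{x+\nu}=E^\nu T_x,\qquad T_xF^\nu=F^{x+\nu}=F^\nu T_x.
\]
For instance, $T_xF^\nu=L(\pi(\pi\ot1),(1\ot a)\iota)=L(\pi,(\pi\ot1)(1\ot a)\iota)$. We therefore obtain operators $E_\al,F_\al$ on $\Ms(V)$ of degrees $\al,-\al$. They are natural in $V$ and independent of $\nu$.

\begin{prop}\label{P:comm}
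There are characters $\chi_\al:X\to\CC^\times$ such that, after each $E_\al$ is multiplied by a nonzero constant,
\begin{equation}\label{eq:comm}
[E_\al,F_\beta]=\delta_{\al,\beta}\,\chi_\al(\mu)\,[\mu_\al]_\al\qquad\text{on }\Ms_\mu(V)
\end{equation}
for all $V$, all $\mu$ and all simple roots $\al,\beta$.
\end{prop}

\begin{proof}
Choose $\nu\in X^+$ with $\nu_\al=1$ and $\nu_\beta\geq1$. Use the morphisms $b$ for the root $\al$ and the morphisms $a$ for the root $\beta$. By \eqref{eq:L}, with $Y=V_\nu\ot V_\nu$, the products are represented on $\Ms^\lam_\mu(V)$ by
\[
E_\al F_\beta=L(p_1,u_2),\qquad F_\beta E_\al=L(p_2,u_1).
\]
Here $p_1=b(1\ot\pi)$ and $p_2=\pi(1\ot b)$ have source $Y\ot V_\lam$, while $u_1=(1\ot\iota)a$ and $u_2=(1\ot a)\iota$ have target $Y\ot V_{\lam+\mu}$.

Decompose $Y$ into simple summands and use the second rule in \eqref{eq:L}. By (F1), a summand $V_\eta$ contributes only if $\eta\ge2\nu-\al$ and $\eta\ge2\nu-\beta$. By Lemma \ref{L:norm}, the summand $V_{2\nu}$ contributes $L(b_{2\nu,\lam},a_{2\nu,\lam+\mu})$ to both products. This settles the case $\al\ne\beta$.

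For $\al=\beta$ there remains the summand $V_{2\nu-\al}$, with inclusion $i$ and projection $p$. Define scalars by
\[
p_j(i\ot1)=\psi_j(\lam)\,\pi,\qquad (p\ot1)u_j=\varphi_j(\lam+\mu)\,\iota.
\]
Since $L(\pi,\iota)$ is a translation, $[E_\al,F_\al]$ acts on $\Ms_\mu(V)$ by the scalar
\[
B(\mu)=\psi_1(\lam)\varphi_2(\lam+\mu)-\psi_2(\lam)\varphi_1(\lam+\mu)
\]
for any deep $\lam$. Taking a $V$ with $\Ms_\mu(V)\ne0$ shows that this expression is independent of deep $\lam$.

To evaluate it, first take $\mu=0$. The same decomposition of $Y$ gives
\[
p_ju_k=n+\psi_j(\lam)\varphi_k(\lam),\qquad n=b_{2\nu,\lam}a_{2\nu,\lam}\neq0.
\]
Now $p_1u_2=p_2u_1=0$, because $\pi a=0$ and $b\iota=0$. So $\psi_1\varphi_2=\psi_2\varphi_1=-n$. In particular all four scalars are nonzero, and $\psi_1/\psi_2=\varphi_1/\varphi_2$. Call this ratio $r(\lam)$. Then
\[
\tau(\nu,\nu,\lam)=\frac{p_1(P\ot1)u_1}{p_1u_1}=\frac{n}{n+\psi_1\varphi_1}=\frac1{1-r(\lam)}.
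\]
By \eqref{eq:tau}, $r(\lam)=-[\lam_\al+2]/[\lam_\al]$. For general $\mu$ we obtain
\[
B(\mu)=\psi_2(\lam)\varphi_2(\lam+\mu)\big(r(\lam)-r(\lam+\mu)\big)=[\mu_\al]\,\psi(\lam)\,\varphi(\lam+\mu),
\]
where $\psi(\lam)=-[2]\psi_2(\lam)/[\lam_\al]$ and $\varphi(\lam)=\varphi_2(\lam)/[\lam_\al]$ are nowhere zero.

Hence for $\mu_\al\ne0$, the nonzero number $B'(\mu)=\psi(\lam)\varphi(\lam+\mu)$ is independent of deep $\lam$. If $\mu$ and $\mu+x$ both have nonzero level, then
\[
B'(\mu+x)/B'(\mu)=\varphi(\lam'+x)/\varphi(\lam')\qquad\text{for all deep }\lam'.
\]
The common value $\chi_\al(x)$ therefore depends only on $x$, and it is multiplicative in $x$. So $B(\mu)$ is a fixed nonzero multiple of $\chi_\al(\mu)[\mu_\al]$.
\end{proof}

\subsection{Parameters along the Dynkin diagram}

The number $q_\al$ is determined only up to inversion and sign. Inversion does not affect \eqref{eq:comm}. A change of sign preserves \eqref{eq:comm} if we also replace $E_\al$ by $-E_\al$ and $\chi_\al(\mu)$ by $(-1)^{\mu_\al}\chi_\al(\mu)$.

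\begin{prop}\label{P:param}
The choices can be made so that the $q_\al$ come from a parameter $q$, and so that $\chi_\al(\al)=1$ and $\chi_\al(\beta)\chi_\beta(\al)=1$ for all simple roots $\al,\beta$.
\end{prop}

\begin{proof}
Let $v$ span the weight space of weight $\lam$ in $\Ms(V_\lam)$. It is killed by every $E_\al$. If $\lam_\al=1$, then $E_\al F_\al v\neq0$, while $F_\al^2v=0$ for weight reasons. Thus
\[
0=E_\al F_\al^2v=\chi_\al(\lam)\big(1-\chi_\al(\al)^{-1}\big)F_\al v,
\]
and $\chi_\al(\al)=1$.

Let $\al\ne\beta$. Put $c=\chi_\beta(\al)^{-1}$, $\varepsilon=c\,\chi_\al(\beta)^{-1}$ and $m=-\langle\beta,\al^\vee\rangle$, and take $\lam$ with $n=\lam_\al\ge1$ and $l=\lam_\beta\ge2$. Applying $E_\al$ and $E_\beta$ shows that $F_\al F_\beta v$ and $F_\beta F_\al v$ are independent unless
\begin{equation}\label{eq:det}
[n]_\al[l]_\beta=\varepsilon\,[n+m]_\al\,[l-\langle\al,\beta^\vee\rangle]_\beta.
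\end{equation}
If $\al$ and $\beta$ are orthogonal, the weight $\lam-\al-\beta$ has multiplicity one. So \eqref{eq:det} holds, and $\varepsilon=1$.

Suppose next that $\langle\al,\beta^\vee\rangle=-1$. The ratios $[l+1]_\beta/[l]_\beta$ are pairwise distinct, so for each $n\geq1$ we can choose $\lam$ such that \eqref{eq:det} fails. There are only two ways to write $\al+2\beta$ as a sum of positive roots. Hence the weight $\lam-\al-2\beta$ has multiplicity at most two, and there is a nontrivial relation
\[
\big(xF_\beta^2F_\al+yF_\beta F_\al F_\beta+zF_\al F_\beta^2\big)v=0.
\]
Applying $E_\beta$ and dividing by $\chi_\beta(\lam)$ gives
\[
[l]_\beta\big(c[2]_\beta x+y\big)F_\beta F_\al v+[l-1]_\beta\big(cy+[2]_\beta z\big)F_\al F_\beta v=0.
\]
So we may take $(x,y,z)=(1,-c[2]_\beta,c^2)$. Applying $E_\al$ instead, and using $F_\beta^2v\ne0$, we get
\[
[n]_\al-\varepsilon[2]_\beta[n+m]_\al+\varepsilon^2[n+2m]_\al=0\qquad(n\ge1).
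\]
Now $[n]_\al+[n+2m]_\al=(q_\al^m+q_\al^{-m})[n+m]_\al$, and the sequences $[n+m]_\al$ and $[n+2m]_\al$ are linearly independent. Therefore
\begin{equation}\label{eq:edge}
\varepsilon^2=1,\qquad q_\beta+q_\beta^{-1}=\varepsilon\,(q_\al^m+q_\al^{-m}).
\end{equation}

Each component of the Dynkin diagram is a tree. Start at a short root, choose its $q_\al$ different from $-1$, and move outwards. At each step from $\al$ to $\beta$ we have $\langle\al,\beta^\vee\rangle=-1$, so changing the sign of $q_\beta$ changes the sign of $\varepsilon$. Choose the sign so that $\varepsilon=1$. By \eqref{eq:edge} we then have $q_\beta=q_\al^m$, after inverting $q_\beta$ if necessary. Since $m=(\beta,\beta)/(\al,\al)$, this proves the proposition.
\end{proof}

We now remove the characters. Extend $\chi(\al,\mu)=\chi_\al(\mu)$ to a bicharacter of $Q\times X$. It is alternating on $Q\times Q$. Order the simple roots, and define a bicharacter of $Q\times Q$ by $\theta(\al,\beta)=1$ for $\al\le\beta$ and $\theta(\beta,\al)=\chi(\al,\beta)$ for $\al<\beta$. Since $\CC^\times$ is divisible, $\theta$ extends to $Q\times X$. The bicharacter
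\[
\theta'(\mu,\al)=\theta(\al,\mu)\chi(\al,\mu)
\]
of $X\times Q$ agrees with $\theta$ on $Q\times Q$. On $\Ms_\mu(V)$ set
\[
e_\al=\theta(\al,\mu)E_\al,\qquad f_\al=\theta'(\mu,\al)^{-1}F_\al.
\]
Then on this space
\[
[e_\al,f_\beta]=\theta(\al,\mu)\,\theta(\al,\beta)^{-1}\,\theta'(\mu,\beta)^{-1}\,[E_\al,F_\beta],
\]
so \eqref{eq:comm} becomes \eqref{eq:uq}. Thus $\Ms(V)$ is an object of $\Rep(\GG_q)$. Since $\Ms(V_\lam)$ has the Weyl character, it is simple by (Q1). Hence
\[
\Ms:\cC\to\Rep(\GG_q)\quad\text{is an equivalence of linear categories.}
\]

\subsection{The tensor product}\label{S:tensor}

Choose representatives for $X/Q$, including $0$. For representatives $x,y$ and for $\gamma,\gamma'\in Q$, put
\[
\sigma(x+\gamma,y+\gamma')=\theta(\gamma,y)\,\theta'(x,\gamma')\,\theta(\gamma,\gamma').
\]
Then for all $\mu,\nu\in X$ and $\gamma\in Q$,
\begin{equation}\label{eq:sig}
\sigma(\mu+\gamma,\nu)=\sigma(\mu,\nu)\theta(\gamma,\nu),\qquad\sigma(\mu,\nu+\gamma)=\sigma(\mu,\nu)\theta'(\mu,\gamma).
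\end{equation}
It follows that
\[
\omega(\lam,\mu,\nu)=\frac{\sigma(\lam,\mu)\,\sigma(\lam+\mu,\nu)}{\sigma(\mu,\nu)\,\sigma(\lam,\mu+\nu)}
\]
is unchanged when an element of $Q$ is added to any argument. So $\omega$ is a $3$-cocycle on $X/Q$.

By \eqref{eq:tri}, the filtration of \eqref{eq:path} by height passes to an increasing filtration of $\Ms(V\ot W)$, and concatenation induces an isomorphism
\[
\Ms(V)\ot\Ms(W)\to\mathsf{gr}\,\Ms(V\ot W),\qquad v\ot w\mapsto v*w.
\]
Again by \eqref{eq:tri}, $E_\al$ raises the filtration by at most $h(\al)$, and $F_\al$ preserves it. On the associated graded space they act by $E_\al(v*w)=E_\al v*w$ and $F_\al(v*w)=v*F_\al w$. For $v,w$ of weights $\mu,\nu$, put $j(v\ot w)=\sigma(\mu,\nu)\,v*w$. Then \eqref{eq:sig} gives
\begin{equation}\label{eq:lead}
e_\al\, j(v\ot w)=j(e_\al v\ot w),\qquad f_\al\, j(v\ot w)=j(v\ot f_\al w).
\end{equation}
Suppose that $v$ has minimal height in $\Ms(V)$, or that $w$ has maximal height in $\Ms(W)$. Then there are no terms of smaller height in the weight $\mu+\nu$, so $v*w$ is a well-defined element of $\Ms(V\ot W)$ itself.

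Filter $\Ms(V)\ot\Ms(W)$ by the height of the first factor.

\begin{prop}\label{P:J}
There are natural isomorphisms $J_{V,W}:\Ms(V)\ot\Ms(W)\to\Ms(V\ot W)$ in $\Rep(\GG_q)$ that preserve the filtrations and induce $j$ on the associated graded spaces.
\end{prop}

\begin{proof}
By semisimplicity we may assume that $V$ and $W$ are simple. Let $v^-\in\Ms(V)$ be a lowest weight vector, of weight $-\lam$, and let $w^+\in\Ms(W)$ be a highest weight vector. By \eqref{eq:lead} and the observation following it,
\[
e_\al^{\lam_\al+1}j(v^-\ot w^+)=j(e_\al^{\lam_\al+1}v^-\ot w^+)=0
\]
holds in $\Ms(V\ot W)$. So (Q2) provides a morphism $J$ with $J(v^-\ot w^+)=j(v^-\ot w^+)$.

Let $\mathbf e$ be a monomial in the $e_\al$ and $\mathbf f$ a monomial in the $f_\al$. By \eqref{eq:cop}, the vector $\mathbf{fe}(v^-\ot w^+)$ equals $\mathbf ev^-\ot\mathbf fw^+$ modulo terms of smaller height. By \eqref{eq:lead}, its image under $J$ equals $j(\mathbf ev^-\ot\mathbf fw^+)$ modulo terms of smaller height. The vectors $\mathbf ev^-\ot\mathbf fw^+$ span $\Ms(V)\ot\Ms(W)$. Induction on height now shows that $J$ is filtered and induces $j$. In particular $J$ is bijective.
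\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
In view of Propositions \ref{P:piv} and \ref{P:braid}, it remains to prove that (b) implies (c). Let $U,V,W$ be simple. We claim that
\begin{equation}\label{eq:hex}
J_{U\ot V,W}(J_{U,V}\ot1)=\omega\cdot J_{U,V\ot W}(1\ot J_{V,W}),
\end{equation}
where $\omega$ is evaluated at the classes of $U,V,W$ in $X/Q$.

Let $u^-\in\Ms(U)$ be a lowest weight vector, $v\in\Ms(V)$ any weight vector, and $w^+\in\Ms(W)$ a highest weight vector, of weights $\lam,\mu,\nu$. When the two composites of $J$'s in \eqref{eq:hex} are applied to $u^-\ot v\ot w^+$, each of the four maps acts on a tensor whose first factor is $u^-$ or whose last factor is $w^+$. No lower terms can occur. The results are therefore
\[
\sigma(\lam,\mu)\sigma(\lam+\mu,\nu)\,(u^-*v)*w^+
\quad\text{and}\quad
\sigma(\mu,\nu)\sigma(\lam,\mu+\nu)\,u^-*(v*w^+).
\]
Concatenation is associative, so \eqref{eq:hex} holds on $u^-\ot\Ms(V)\ot w^+$. By \eqref{eq:cop}, this subspace generates $\Ms(U)\ot\Ms(V)\ot w^+$ under the $e_\al$, and the latter generates the whole tensor product under the $f_\al$. Both sides of \eqref{eq:hex} are module maps, which proves the claim.

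Since $\Ms(V_0)$ is the unit object, $(\Ms,J)$ is a monoidal equivalence from $\cC$ to a twist of $\Rep(\GG_q)$. Undoing the twist of Proposition \ref{P:Om} gives (c). Finally, in $\Rep(\GG_q)^\omega$ the number $\tau_\al$ is computed in the third tensor power of the two-dimensional $U_{q_\al}(\mathfrak{sl}_2)$-module, where it is the Temperley--Lieb parameter $(q_\al+q_\al^{-1})^{-2}$.
\end{proof}

\subsection{Exceptional groups and unitary categories}

For the simply connected simple groups, the possible twists are as follows.
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|}\hline
type&$\mathsf A_{n-1}$&$\mathsf B_n,\mathsf C_n,\mathsf E_7$&$\mathsf D_{2n+1}$&$\mathsf D_{2n}$&$\mathsf E_6$&$\mathsf G_2,\mathsf F_4,\mathsf E_8$\\\hline
$H^3(X/Q,\CC^\times)$&$\ZZ_n$&$\ZZ_2$&$\ZZ_4$&$\ZZ_2^3$&$\ZZ_3$&$0$\\\hline
\end{tabular}
\end{center}
On the tensor powers of a simple object, a twist changes the associator only by scalars. So Theorem \ref{T:main} answers the question about centralizer algebras raised in the introduction.

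\begin{cor}
Let $\GG$ be simple and simply connected, and let $\cC$ be a pivotal or braided category of type $\GG$. There is a parameter $q$ such that, for every simple object $V$, the algebras $\End(V^{\ot k})$, together with the maps
\[
\End(V^{\ot k})\ot\End(V^{\ot l})\to\End(V^{\ot(k+l)}),
\]
are those of the corresponding $\GG_q$-module. In types $\mathsf G_2$, $\mathsf F_4$ and $\mathsf E_8$, the category $\cC$ is equivalent to $\Rep(\GG_q)$ itself. In particular, every pivotal category of one of these three types admits a braiding.
\end{cor}

\begin{cor}
Let $\GG$ be semisimple and simply connected. Every rigid $C^*$-tensor category of type $\GG$ is unitarily monoidally equivalent to $\Rep(\GG_q)^\omega$, where $q>0$ on each simple factor and $\omega$ takes values in the unit circle.
\end{cor}

\begin{proof}
Such a category is pivotal, so Theorem \ref{T:main} applies. The numbers $\tau_\al$ and $x_n$ of Lemma \ref{L:tau} are nonzero traces of products of two orthogonal projections, hence positive. By \eqref{eq:rec} the sequence $x_n$ decreases, and its limit $x$ satisfies $\tau_\al=x(1-x)\le1/4$. So in Proposition \ref{P:param} we may start with $q_\al>0$. Since $X/Q$ is finite, $\omega$ may be taken to have modulus one.

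Both categories are semisimple, so the equivalence $\Ms$ may be taken to be a $*$-functor. Now replace each $J_{V,W}$ by the unitary factor in its polar decomposition, as in \cite{R}. The positive factors $|J_{V,W}|$ are natural in both variables with respect to all morphisms of the target category, because $\Ms$ is an equivalence. Hence on each side of \eqref{eq:hex} the unitary factor of the product is the product of the unitary factors. So the new maps again define a monoidal structure.
\end{proof}

\begin{remark}
The categories in the last corollary are the representation categories of the twisted $q$-deformations constructed by Neshveyev and Yamashita \cite{NY1}. Thus every compact quantum group with the fusion rules of a simply connected compact Lie group is monoidally equivalent to one of theirs.
\end{remark}

\end{document}
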